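\documentclass[10pt,letterpaper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\newtheorem{remark}{Remark}
\def\pa{\partial}
\def\R{\mathbb R}
\def\n{\mathbf n}
\def\cN{\mathcal N}
\def\cL{\mathcal L}
\def\cC{\mathcal C}
\def\cH{\mathcal H}
\def\cE{\mathcal E}
\def\cB{\mathcal B}
\def\cM{\mathcal M}
\def\ve{\varepsilon}
\def\az{A^{(0)}}

\begin{document}

\title{Scattering from infinity for monopoles of the Yang-Mills-Higgs equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct multi-monopole solutions of the $SU(2)$ Yang-Mills-Higgs equations on Minkowski space, in the Prasad-Sommerfield limit. Given any number of monopoles and antimonopoles with distinct velocities, we find a smooth finite energy solution which splits into them as $t\to\infty$ and radiates no energy. The velocities may be arbitrarily close to the speed of light. Earlier rigorous results on monopole motion concern slow monopoles of one sign on finite time intervals. The charges sit at finitely many points of timelike infinity and generate a homogeneous long-range field. This field forces a logarithmic correction to the trajectories, which we compute exactly, and which is present even for monopoles that exert no static force on each other.
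\end{abstract}

\maketitle

\section{Introduction}
This paper concerns the long-time dynamics of magnetic monopoles for the $SU(2)$ Yang-Mills-Higgs (YMH) equations on $\R^{3+1}$ without Higgs potential:\footnote{We identify $\mathfrak{su}(2)$ with Euclidean $\R^3$, the bracket being the cross product. The ranges of the indices are $\mu,\nu\in\{0,\dots,3\}$, $I,J\in\{0,\dots,4\}$, $m,n,K\in\{1,\dots,4\}$ and $i,l,l'\in\{1,2,3\}$. Repeated indices are summed. The letters $j,k$ label monopoles and are never summed implicitly.}
\begin{equation}\label{YMH}
D^\nu F_{\mu\nu}+[\Phi,D_\mu\Phi]=0,\qquad D^\mu D_\mu\Phi=0 .
\end{equation}
Here $D_\mu=\pa_\mu+[A_\mu,\cdot]$ and $F_{\mu\nu}=\pa_\mu A_\nu-\pa_\nu A_\mu+[A_\mu,A_\nu]$. We add a coordinate $x^4$ on which nothing depends, and put $A_4=\Phi$, so that $F_{\mu4}=D_\mu\Phi$. With the metric $\eta=\mathrm{diag}(-1,1,1,1,1)$, the system and its conserved energy are
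\[
D^JF_{IJ}=0,\qquad E=\frac14\int_{\R^3}\sum_{I,J}|F_{IJ}|^2dx .
\]
For $\xi\in\R^3$, $r=|\xi|$, $\omega=\xi/r$ and $\sigma=\pm1$, the fields
\begin{equation}\label{BPS}
\bar A_0=0,\qquad \bar A_i=\Big(\frac r{\sinh r}-1\Big)\,\omega\times\pa_i\omega,\qquad \bar A_4=\sigma\Big(\coth r-\frac1r\Big)\omega
\end{equation}
form a smooth static solution of energy $4\pi$, found by Prasad-Sommerfield \cite{PS}. We call it the monopole if $\sigma=1$ and the antimonopole if $\sigma=-1$. A Lorentz boost gives a travelling solution $A^{\sigma,v}(x-vt)$, with curvature $F^{\sigma,v}(x-vt)$, for every $|v|<1$.

Global regularity for \eqref{YMH} is due to Eardley-Moncrief \cite{EM}. The static force between monopoles of the same sign vanishes \cite{M77}, and static solutions containing several of them exist \cite{JT}. Manton \cite{M82} proposed that slow monopoles follow geodesics in the moduli space of static solutions, and Atiyah-Hitchin \cite{AH} derived from this a picture of monopole scattering. Stuart \cite{St} justified the approximation for small speeds $O(\epsilon)$ and times $O(\epsilon^{-1})$. A scattering process, however, is defined by its states at infinite time. This leads to the following question, which to our knowledge has remained open:
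\begin{quote}
Given velocities $v_1,\dots,v_N$, does \eqref{YMH} have a solution which consists, as $t\to\infty$, of $N$ monopoles moving with these velocities and of nothing else?
\end{quote}
The difficulty is that each monopole carries two Coulomb fields, one magnetic and one scalar. Their effect on the other monopoles accumulates without bound, and the linearized operator has zero modes but no spectral gap.

We answer the question using an idea from the work of Chen \cite{C} on the massive Maxwell-Klein-Gordon equations. There the charge is a density at timelike infinity. It determines a homogeneous potential through an elliptic equation on the unit hyperboloid, and the potential determines a logarithmic correction. With these built into an approximate solution, one solves backward in time and recovers the gauge condition afterwards. We carry this out for charges that are concentrated at points of the hyperboloid.

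\subsection{Main results}
Let $v_1,\dots,v_N\in\R^3$ be distinct with $|v_j|<1$, let $\sigma_j\in\{\pm1\}$, and let $y_j\in\R^3$. Put
\[
\gamma_j=(1-|v_j|^2)^{-\frac12},\qquad u_j=\gamma_j(1,v_j),\qquad \gamma_{jk}=-\eta(u_j,u_k).
\]
Then $\gamma_{jk}>1$ for $j\ne k$. We define the corrected trajectories
\begin{equation}\label{traj}
x_j(t)=v_jt+\mathbf c_j\ln t+y_j,\qquad
\mathbf c_j=\sum_{k\neq j}\gamma_k\,\frac{\gamma_{jk}-\sigma_j\sigma_k}{(\gamma_{jk}^2-1)^{3/2}}\,(v_j-v_k).
\end{equation}

\begin{thm}[Scattering from infinity]\label{main}
For every $N\ge2$ and all such $(\sigma_j,v_j,y_j)$, there are $T_0,\kappa_0>0$ and a smooth finite energy solution of \eqref{YMH} on $[T_0,\infty)\times\R^3$ with the following properties, for every $\ve>0$.
\begin{enumerate}
\item On $\{|x-x_j(t)|\le\kappa_0t\}$ there is a gauge in which
\[
\big|\pa_x^{\le1}\big(A-A^{\sigma_j,v_j}(x-x_j(t))\big)\big|\lesssim t^{-1+\ve},\qquad
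\big|F-F^{\sigma_j,v_j}(x-x_j(t))\big|\lesssim \frac{t^{-1+\ve}}{\langle x-x_j(t)\rangle^{2}}+t^{-2+\ve}.
\]
\item Outside these $N$ regions the energy at time $t$ is $O(t^{-1+\ve})$, and with $z=(t,x)$,
\[
|\Phi|=1-\sum_j\big(\eta(z,u_j)^2+\eta(z,z)\big)^{-\frac12}+O(t^{-2+\ve}).
\]
\item The total energy is exactly $4\pi\sum_j\gamma_j$. The field $\Phi(t,\cdot)$ has exactly $N$ zeros, located at $x_j(t)+O(t^{-1+\ve})$.
\end{enumerate}
\end{thm}

\begin{remark}
Let $y$ range over the unit hyperboloid, with distance $d$ and Laplacian $\triangle_y$. Inside the light cone, (2) says that $1-|\Phi|\sim U(y)/\sqrt{t^2-|x|^2}$, where
\[
U(y)=\sum_j\frac1{\sinh d(y,u_j)},\qquad -(\triangle_y+1)U=4\pi\sum_j\delta_{u_j}.
\]
This is the elliptic equation of \cite{C,CL} with an atomic source.
\end{remark}

\begin{remark}
All the coefficients in the sum \eqref{traj} are positive. Hence $\mathbf c_j\ne0$ whenever $v_j$ is a vertex of the convex hull of the velocities, whatever the signs are. For two monopoles of the same sign with $v_1=-v_2\to0$, we get $|\mathbf c_1-\mathbf c_2|\to1$. This agrees with the radial geodesics of the asymptotic moduli space metric $(1-2/r)dr^2$ of \cite{AH,M85}.
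\end{remark}

\begin{remark}
We do not address uniqueness or stability of these solutions, nor the case of equal velocities.
\end{remark}

\subsection{Related works}
The forces between moving monopoles were computed formally by Manton \cite{M85}, Gibbons-Manton \cite{GM} and Bak-Lee-Lee \cite{BLL}. The coefficient $\mathbf c_j$ is what the point particle force law predicts.

For dispersive fields, scattering from infinity was developed by Lindblad-Schlue \cite{LS}. It was carried out for the massless Maxwell-Klein-Gordon system in \cite{He,DMWY}, and for waves coupled to massive fields in \cite{CL,C,Bo}. The solutions in these works contain no solitons.

The backward construction of multi-solitons goes back to Merle \cite{Me} and Martel \cite{Ma}. See C\^ote-Mu\~noz \cite{CM} for Klein-Gordon equations, Martel-Merle \cite{MM} for the energy critical wave equation in five dimensions, and Krieger-Martel-Rapha\"el \cite{KMR} for two Hartree solitons with Coulomb interaction. Closest to our problem is the work of Kadar \cite{K} on the scalar energy critical wave equation in three dimensions, whose solitons also have $1/r$ tails. From it, and from the gluing construction of Hintz \cite{Hi}, we take the strategy of alternating between a model problem at the solitons and one away from them. Foliations that are flat near each soliton also appear in \cite{K}. The only nonelementary fact about monopoles that we use is a theorem of Taubes \cite{T}, recalled in Section \ref{secstatic}.

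\subsection{Idea of proof}
\subsubsection{The logarithmic correction}
Away from the monopoles the fields are abelian, and we take the sum of the boosted Coulomb fields. Along the $j$-th line the other charges produce a field of size $s^{-2}$, where $s$ is the proper time. The resulting error can be removed only if it is orthogonal to the zero modes of the monopole. This condition prescribes an acceleration of size $s^{-2}$, hence a logarithmic displacement. We put the displacement into the coordinates, so that the monopoles stay on straight lines and the flat metric acquires small variable coefficients.

\subsubsection{The approximate solution}
We then gain one power of decay at a time by solving the static equation at each monopole, solving an abelian wave equation from infinity, and adjusting the positions and electric charges. No gauge is imposed at this stage. The error of any approximate solution is a covariantly conserved current, and this makes the gauge terms of lower order in each step.

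\subsubsection{Scattering from infinity}
Once the error decays faster than any power, a backward estimate with any polynomial loss is enough. The natural energy degenerates on the zero modes. However, the components of the curvature of the approximate solution solve the linearized equation up to rapidly decaying terms. Subtracting them restores coercivity at the cost of errors of relative size $1/t$.

\section{Notations, Preliminaries}
Implicit constants may depend on the data $(\sigma_j,v_j,y_j)$, on $\ve$ and on the number of derivatives. We fix a smooth $\chi:\R\to[0,1]$ with $\chi=1$ on $(-\infty,1]$ and $\chi=0$ on $[2,\infty)$.

\subsection{Linearization}
Let $g$ be a flat Lorentzian metric on a domain of $\R^4$, extended by adding $(dx^4)^2$. Let $D$ include its Levi-Civita connection, and put $\cN_I=\cN_I[g,A]=D^JF_{IJ}$. For every $A$,
\begin{equation}\label{cons}
D^I\cN_I=0 .
\end{equation}
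The difference $\cN[g,A+a]-\cN[g,A]$ equals $Pa$ plus terms of the form $[a,Da]$ and $[a,[a,a]]$, where
\begin{equation}\label{P}
\begin{split}
(Pa)_I&=D^J(D_Ia_J-D_Ja_I)+[a^J,F_{IJ}]=(\cL a)_I+D_ID^Ja_J,\\
(\cL a)_I&=-D^JD_Ja_I-2[F_{IJ},a^J].
\end{split}
\end{equation}
We write $P[A]$ for this operator when $g=\eta$. If $e$ is a parallel vector field, the Bianchi identity gives
\begin{equation}\label{curv}
\cL\big(F(e,\cdot)\big)_I=e^J(D_J\cN_I-D_I\cN_J).
\end{equation}

\subsection{The static monopole}\label{secstatic}
A bar refers to \eqref{BPS}, and $\n=\sigma\omega$. The rescaled fields $\bar A^M(\xi)=M\bar A(M\xi)$ are also static solutions. For $r\geq1$ and $M$ near $1$, they agree with
\[
\check A^M_0=0,\qquad \check A^M_i=-\omega\times\pa_i\omega,\qquad \check A^M_4=(M-1/r)\n
\]
up to terms that decay exponentially with all derivatives in $(M,\xi)$. For the connection $\check A^M$ the section $\n$ is parallel and the curvature is $f\n$, where
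\begin{equation}\label{coul}
f_{0I}=0,\qquad f_{il}=-\sigma\epsilon_{ill'}\omega_{l'}r^{-2},\qquad f_{i4}=\omega_ir^{-2}.
\end{equation}
This real $2$-form is closed and coclosed for $r>0$. At $\bar A$, with $s$ as the time variable, $\cL=\pa_s^2+L$, where
\[
(La)_0=-\bar D_n\bar D_na_0,\qquad (La)_m=-\bar D_n\bar D_na_m-2[\bar F_{mn},a_n].
\]
Linearizing \eqref{cons} gives
\begin{equation}\label{divL}
\bar D_m(La)_m=-\bar D_n\bar D_n(\bar D_ma_m).
\end{equation}
Define $\psi^K_I=\bar F_{KI}$. These fields are $O(r^{-2})$ and satisfy $L\psi^K=P[\bar A]\psi^K=0$ by \eqref{curv}. Since $\bar A$ is odd in $\xi$, they are even in $\xi$. The Bogomolny equation $\bar F_{il}=-\sigma\epsilon_{ill'}\bar F_{l'4}$ implies that they are pointwise orthogonal and of equal length. Thus
\begin{equation}\label{gram}
\int\psi^K\cdot\psi^{K'}d\xi=4\pi\delta^{KK'},\qquad \int\psi^K\cdot\phi^{K'}d\xi=\delta^{KK'},
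\end{equation}
where $\phi^K$ is a suitable constant multiple of $\chi(2r)\psi^K$.

Let $\cH$ be the completion of $C_c^\infty(\R^3)$ in the norm $\|a\|_\cH^2=\sum_n\|\bar D_na\|_{L^2}^2$, for fields with any number of components. By the inequalities of Kato, Hardy and Sobolev, it controls $\|a/r\|_{L^2}+\|a\|_{L^6}$.

\begin{thm}[Taubes \cite{T}; see also \cite{AH,St}]\label{taubes}
The linearized Bogomolny operator with gauge fixing,
\[
\mathcal D(a_1,\dots,a_4)=\big(\bar D_ma_m,\ \epsilon_{ill'}\bar D_la_{l'}+\sigma(\bar D_ia_4-\bar D_4a_i)\big),
\]
is Fredholm from $\cH$ to $L^2$, and its kernel has dimension four.
\end{thm}

The kernel is therefore spanned by the $\psi^K$. The bilinear form $\cB$ of $L$ satisfies $\cB(a,a)=\|a_0\|_\cH^2+\|\mathcal Da\|_{L^2}^2$, by the second variation of the Bogomolny identity for the energy. Hence
\begin{equation}\label{coer}
\cB(a,a)\gtrsim\|a\|_\cH^2\qquad\text{if }\int a\cdot\phi^Kd\xi=0\text{ for all }K .
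\end{equation}

\subsection{Rest frames and the foliation}
Let $\pi_j$ be the $\eta$-orthogonal projection of $\R^{3+1}$ onto $u_j^\perp$, which we identify with $\R^3$ by the pure boost. Put
\begin{equation}\label{cj}
c_j=\pi_j(0,\mathbf c_j)=-\sum_{k\ne j}\frac{\gamma_{jk}-\sigma_j\sigma_k}{(\gamma_{jk}^2-1)^{3/2}}\,\pi_ju_k,\qquad b_j=\pi_j(0,y_j)+c_j\ln\gamma_j .
\end{equation}
The $j$-th rest frame $(s_j,\xi_j)$ is defined by $z=b_j+s_ju_j+\xi_j$ with $\xi_j\in u_j^\perp$. We write $r_j=|\xi_j|$.

We next choose a smooth function $H\geq\frac12$ on $\R^3$ with the following properties. It is constant for large $|x|$, it satisfies $|\nabla H|<1$ and $H-x\cdot\nabla H>0$, and near $u_j$ its graph is the plane $u_j+u_j^\perp$. To obtain it, start from the radial function with $H(0)=1$ and $H'(r)=\varsigma(r)r/\sqrt{1+r^2}$, where $\varsigma$ is a nonincreasing cutoff equal to $1$ on a large interval. Then $H-rH'\ge1-\varsigma+\varsigma/\sqrt{1+r^2}>0$, and the graph is the unit hyperboloid near each $u_j$. Flattening it there is an arbitrarily small change in $C^1$.

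The hypersurfaces $\Sigma_\tau=\{t=\tau H(x/\tau)\}$ are uniformly spacelike and foliate $\{t>0\}$, with $\tau\approx t$ and lapse comparable to $1$. We work on $\Omega_T=\{\tau\ge T\}$. For $\kappa$ small and $T$ large, the subsets
\[
\cC_j=\{r_j<4\kappa s_j\}\quad(1\le j\le N)
\]
of $\Omega_T$ are at distance $\gtrsim t$ from each other, and $\tau=s_j$ on $\cC_j$. Together with $\cC_0=\{r_j>3\kappa s_j\text{ for all }j\}$ they cover $\Omega_T$. Define
\[
\chi_j=\chi\Big(\frac{r_j}{\kappa s_j}\Big),\qquad \theta=\prod_j(1-\chi(r_j)),\qquad \rho=\min_j\langle r_j\rangle,\qquad R=t+|x|,
\]
with $\chi_j=0$ outside $\cC_j$. Then $\rho\lesssim R$, and $\rho\approx R$ away from the sets $\{\chi_j=1\}$. On $\cC_j$ we use components in the $j$-th rest frame, often drop the index $j$, and let $\bar A,\n,\psi^K,\phi^K$ refer to $\sigma=\sigma_j$. A dot denotes $d/ds$.

\subsection{The field of the charges}
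Let $f^k$ be the form \eqref{coul} in the $k$-th rest frame, with $\sigma=\sigma_k$. On $\cC_j$, the other charges produce
\[
f^{ex}=\sum_{k\ne j}f^k,\qquad \varphi^{ex}=1-\sum_{k\neq j}\frac1{r_k},\qquad M_j(s)=\varphi^{ex}(s,0).
\]
Here $f^{ex}_{\mu4}=\pa_\mu\varphi^{ex}$ and $|\pa^\alpha f^{ex}|\lesssim s^{-2-|\alpha|}$. The Poincar\'e lemma in $\xi$ gives $f^{ex}=d(M_jdx^4+\beta)$, where
\[
\beta_i=\int_0^1\lambda\,\xi^lf^{ex}_{li}(s,\lambda\xi)d\lambda,\qquad \beta_I=\int_0^1\xi^lf^{ex}_{lI}(s,\lambda\xi)d\lambda\quad(I=0,4).
\]
We define the first approximation on $\cC_j$ by
\begin{equation}\label{A0}
\az=\chi_j\bar A^{M_j(s)}+(1-\chi_j)\check A^{M_j(s)}+\theta\beta\n .
\end{equation}
On $\cC_j\cap\cC_0$ it satisfies
\begin{equation}\label{abel}
D\n=0,\qquad F=\sum_kf^k\n,\qquad \Phi=\Big(1-\sum_k\frac1{r_k}\Big)\n .
\end{equation}
The periods of $\sum_kf^k$ on $\cC_0$ lie in $4\pi\mathbb Z$, so its spacetime part is the curvature of an oriented Euclidean plane bundle. Adding a trivial line $\R\n$, we obtain fields on $\cC_0$ that satisfy \eqref{abel}. The overlaps $\cC_j\cap\cC_0$ are disjoint and simply connected, so on each of them the two definitions are gauge equivalent by a map preserving $\n$. They therefore glue to a field $\az$ on an oriented Euclidean bundle of rank three over $\Omega_T$. This bundle is trivial because $\Omega_T$ is contractible, but we keep using the gauge \eqref{A0} on $\cC_j$.

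\subsection{Symbol classes}
A smooth function of $s$ is in $S^p$ if its derivative of order $h$ is $O(s^{-p-h+\ve})$ for all $h\geq0$ and $\ve>0$. A smooth function $w$ on $\Omega_T$ is in $S^{p,q}$ if, for all $h$, $\alpha$ and $\ve>0$,
\begin{equation}\label{symb}
|\pa_s^h\pa_\xi^\alpha w|\lesssim R^{-p-h+\ve}\rho^{-q-|\alpha|}\ \text{ on }\cC_j\ (j\geq1),\qquad |\pa^\alpha w|\lesssim R^{-p-q-|\alpha|+\ve}\ \text{ on }\cC_0 .
\end{equation}
We put $S^{p,\infty}=\bigcap_qS^{p,q}$. A Lie algebra valued $w$ is in $S^{p,q}$ if it satisfies \eqref{symb} and, \emph{in addition, $[\theta\n,w]$ satisfies \eqref{symb} for every $q$}. On $\cC_0$ we use the covariant derivatives of $\az$ here. The extra condition says that the massive components, those orthogonal to $\n$, are localized at the monopoles. Tensors are treated componentwise.

The following rules are immediate, since $D(\theta\n)\in S^{0,\infty}$. Orders add under multiplication by scalars, and
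\begin{equation}\label{rules}
S^{p+1,q}\subset S^{p,q+1}\subset S^{p,q},\qquad D_IS^{p,q}\subset S^{p,q+1},\qquad [S^{p,q},S^{p',q'}]\subset S^{p+p',\infty}.
\end{equation}
Away from the sets $\{\chi_j=1\}$, the class $S^{p,q}$ depends only on $p+q$.

If $A-\az\in S^{2,0}$, then $F\in S^{0,2}$, and on $\cC_j$
\begin{equation}\label{comp}
\begin{gathered}
A-\bar A^{M_j(s)}\in S^{2,-1},\qquad A-\bar A\in S^{1,0},\qquad |A-\bar A|\lesssim s^{-1},\\
F-\bar F^{M_j(s)}\in S^{2,0},\qquad F-\bar F\in S^{1,1}.
\end{gathered}
\end{equation}
Here $\bar F^M$ is the curvature for constant $M$. The difference $\bar F^{M_j(s)}-\bar F$ and its derivatives are $O(s^{-1}e^{-r/4})$.

For a real $1$-form $w$, let $(\cM w)_I=\pa^J(\pa_Iw_J-\pa_Jw_I)$. Then
\begin{equation}\label{K}
P[\az](w\n)=(\cM w)\n\ \text{ on }\cC_0,\qquad P[\bar A](\theta w\n)=\theta(\cM w)\n+\mathcal Kw\ \text{ on }\cC_j,
\end{equation}
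where $\mathcal K$ is a first order operator whose coefficients are independent of $s$ and decay exponentially in $r$.

\section{The two model problems}
\subsection{The static problem}
\begin{lem}\label{inner}
Let $G\in S^{p,2}$ be supported in $\{r_j\le2\kappa s_j\}$, with $\int G\cdot\psi^Kd\xi=0$ for all $s$ and $K$. For each $s$ there is a unique $a\in\cH$ with $La=G$ and $\int a\cdot\phi^Kd\xi=0$. It satisfies $\bar D_ma_m\in\cH$, and $a\in S^{p,0}$ on $\cC_j$.
\end{lem}
\begin{proof}
Uniqueness follows from \eqref{coer}. Let $w=(-\triangle_\xi)^{-1}(\theta\n\cdot G)$. The Newton potential of $\langle r\rangle^{-2}\mathbf 1_{r\le s}$ is $O(\ln s)$. With interior estimates, this gives $|\pa_\xi^\alpha w|\lesssim s^{-p+\ve}\langle r\rangle^{-|\alpha|}$ on $\R^3$. For fixed $s$, $w$ is a symbol of order $-1$, so $\theta w\n\in\cH$. Hence $G'=G-L(\theta w\n)$ is orthogonal to the $\psi^K$. It is a Schwartz function of $\xi$ with seminorms $O(s^{-p+\ve})$. All the bounds below carry this factor.

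By \eqref{coer} and Hardy's inequality, there is $a'\in\cH$, orthogonal to the $\phi^K$, with $La'=G'$ and $\|a'\|_{L^6}\lesssim\|rG'\|_{L^2}$. By elliptic regularity, all derivatives of $a'$ are bounded and tend to zero at infinity. For $r\ge2$, and up to exponentially decaying coefficients, $L$ acts on $\n\cdot a'$ as $-\triangle$. It acts on the part $a'^\perp$ orthogonal to $\n$ as $-\check D_i\check D_i+1+O(1/r)$. Kato's inequality gives
\[
(-\triangle+\tfrac12)|a'^\perp|\lesssim r^{-q}\qquad\text{for every $q$ and large $r$.}
\]
By the maximum principle and interior estimates, $a'^\perp$ decays rapidly with all its derivatives. Also $\triangle(\theta\n\cdot a')$ is a Schwartz function, so $\theta\n\cdot a'$ is a symbol of order $-1$.

Since $\theta\phi^K=0$, the field $a=\theta w\n+a'$ is the solution. It has $\bar D_ma_m\in\cH$ and obeys the required bounds with no $s$-derivatives. For the remaining bounds, apply the same argument to $\pa_s^hG\in S^{p+h,2}$.
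\end{proof}

\subsection{The wave equation from infinity}
Let $\Box=-\pa_t^2+\triangle_x$. Its advanced inverse
\[
\Box^{-1}G(t,x)=-\frac1{4\pi}\int_{\R^3}G(t+|x'|,x+x')\frac{dx'}{|x'|}
\]
is defined for decaying functions on $\Omega_T$, and commutes with $\pa_\mu$.

\begin{lem}\label{outer}
If $p\ge2$, $q\in\{2,3\}$ and $G\in S^{p,q}$ is scalar, then $\Box^{-1}G\in S^{p,q-2}$.
\end{lem}
\begin{proof}
Using the cutoffs $\chi_j$, we may assume that in one of the rest frames
\begin{equation}\label{oneframe}
|\pa_s^h\pa_\xi^\alpha G|\lesssim R^{-p-h+\ve}\langle\xi\rangle^{-q-|\alpha|}\quad\text{on all of }\Omega_T.
\end{equation}
By Lorentz invariance, $w=\Box^{-1}G$ is given by
\[
w(s,\xi)=-\frac1{4\pi}\int\frac{G(s+|\xi-\xi'|,\xi')}{|\xi-\xi'|}d\xi' .
\]
At the point where $G$ is evaluated, $t+|x|\gtrsim R+|\xi-\xi'|$. Splitting the integral at $|\xi'|=2\langle\xi\rangle$ gives
\[
|w|\lesssim\int\frac{(R+|\xi-\xi'|)^{-p+\ve}}{|\xi-\xi'|\,\langle\xi'\rangle^q}d\xi'\lesssim R^{-p+2\ve}\langle\xi\rangle^{2-q}.
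\]
Each $\pa_s$ falls on $G$ and gains $R^{-1}$. To estimate $\xi$-derivatives at a point $\xi_0$, split the integral with the cutoff $\chi(4|\xi-\xi'|/\langle\xi_0\rangle)$. In the near part, use $\xi'-\xi$ as the variable of integration. The derivatives then fall on $G$, at points where $\langle\xi'\rangle\approx\langle\xi_0\rangle$. In the far part they fall on the cutoff, the kernel or the time argument of $G$. In all cases each derivative gains $\langle\xi_0\rangle^{-1}$.

Thus $w$ satisfies \eqref{oneframe} with $q-2$ in place of $q$. Outside the cone of this frame we have $\langle\xi\rangle\approx R\gtrsim\rho$. Since $q-2\ge0$, the bounds \eqref{symb} follow there too.
\end{proof}

\section{Constructing the approximate solution}
\subsection{Moving the monopoles}
Given curves $\zeta_j\in S^0$ with values in $u_j^\perp$, define
\[
\Psi(z)=z+\sum_j\chi_j\big(\zeta_j(s_j)+(\dot\zeta_j(s_j)\cdot\xi_j)u_j\big),\qquad g=\Psi^*\eta .
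\]
Then $|\pa^\alpha(\Psi-\mathrm{id})|\lesssim R^{-|\alpha|+\ve}$. Where $\chi_j=1$,
\begin{equation}\label{metric}
g=\eta-\big(2\ddot\zeta\cdot\xi+(\ddot\zeta\cdot\xi)^2-|\dot\zeta|^2\big)ds^2-2(\ddot\zeta\cdot\xi)\,ds\,(\dot\zeta\cdot d\xi)-(\dot\zeta\cdot d\xi)^2 .
\end{equation}
Hence $g-\eta\in S^{2,-1}$ on $\Omega_T$.

We call $(\zeta,A)$ \emph{admissible} if $\zeta_j\in S^0$, $A-\az\in S^{2,0}$ and $\sup|\pa\Psi-\mathrm{Id}|<\frac12$. Changes on bounded sets do not affect any symbol class. So whenever we change $\zeta$, we tacitly cut off the change for bounded $s$ to keep the last condition. For an admissible pair we write $\cN=\cN[g,A]$ and define the obstructions
\[
\Pi_j^K(s)=\int\chi_j\,\cN_m\cdot\psi^K_m\,d\xi .
\]
A term of $\cN$ in $S^{p,1}$ contributes an element of $S^p$ to $\Pi^K_j$.

\begin{lem}\label{vary}
Let $(\zeta,A)$ be admissible and $p\ge2$.
\begin{enumerate}
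\item[(a)] Adding $a\in S^{p,0}$ to $A$ changes $\cN$ by $P[\az]a+S^{p+2,1}$. On $\cC_j$, the term $P[\az]a$ equals $P[\bar A^{M_j(s)}]a$ modulo $S^{p+2,\infty}$, and $P[\bar A]a$ modulo $S^{p+1,\infty}$.
\item[(b)] Let $\mathsf a^1,\dots,\mathsf a^4\in S^{p-2}$, with $\mathsf a^4=0$ if $p=2$. Add $(\mathsf a^1,\mathsf a^2,\mathsf a^3)$ to $\zeta_j$, and add $-d(\chi_j\mathsf a^4)\bar A_4^{M_j(s)}\in S^{p-1,0}$ to $A$. Then $\cN$ changes by an element of $S^{p,2}$ supported in $\cC_j$, and $\Pi_j^K$ changes by $-4\pi\ddot{\mathsf a}^K+S^{p+1}$.
\end{enumerate}
\end{lem}
\begin{proof}
(a) The terms that are nonlinear in $a$, and those produced by a change of the background connection, are brackets. They lie in the stated classes by \eqref{rules} and \eqref{comp}. Replacing $g$ by $\eta$ in \eqref{P} produces $(g-\eta)DDa$, $\pa g\,Da$ and $(g-\eta)[a,F]$, all of which lie in $S^{p+2,1}$.

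(b) We first change $\zeta_j$. The change $\delta g$ of the metric lies in $S^{p,-1}$. The change of $\cN$ is a sum of terms $\delta g\,DF$, $\pa\delta g\,F$ and $\delta g\,\pa g\,F$ with coefficients in $S^{0,0}$, so it lies in $S^{p,2}$. To compute it modulo $S^{p+1,1}$, we may restrict to $\{\chi_j=1\}$, linearize at $(\eta,\bar A)$, and drop $s$-derivatives of $\delta g$. By \eqref{metric},
\[
\delta g=-2\ddot{\mathsf a}^i\xi^ids^2+\mathsf h_{00}(s)ds^2+\mathsf h_{il}(s)d\xi^id\xi^l+S^{p+1,-1},\qquad \mathsf h\in S^p .
\]
We use $\cN^I=|g|^{-\frac12}(\pa_J+[A_J,\cdot])(|g|^{\frac12}F^{IJ})$ and $\bar F_{0I}=0$. The change of $\cN_m$ is then
\[
\chi_j\big(-\ddot{\mathsf a}^i\psi_m^i-\mathsf h_{il}\bar D_i\bar F_{ml}\big)+S^{p+1,1}.
\]
The second term is odd in $\xi$, so it does not contribute to $\Pi^K_j$.

Now let $p\geq3$ and add $a=-d(\chi_j\mathsf a^4)\bar A_4^{M_j(s)}$. By (a), the change of $\cN$ is $P[\bar A^{M_j(s)}]a+S^{p+1,1}$. Terms in which $M_j$ is differentiated lie in $S^{p+1,1}$, since $\dot M_j\in S^2$. So we may treat $M=M_j$ as a constant. As $d(\chi_j\mathsf a^4)$ is closed and $\bar D\bar A^M_4\in S^{0,2}$, we have $\bar D_Ia_J-\bar D_Ja_I\in S^{p-1,2}$. Hence $P[\bar A^M]a\in S^{p-1,3}$, which equals $S^{p+1,1}$ away from $\{\chi_j=1\}$. On $\{\chi_j=1\}$ we have $a=-\dot{\mathsf a}^4\bar A^M_4ds$, and \eqref{P} gives
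\[
(Pa)_0=\dot{\mathsf a}^4\bar D_n\bar D_n\bar A^M_4=0,\qquad (Pa)_m=\ddot{\mathsf a}^4\bar D_m\bar A^M_4=-\ddot{\mathsf a}^4\psi^4_m+S^{p+1,\infty},
\]
where $\bar D$ is taken at scale $M$. The claim follows from \eqref{gram}, because inserting $\chi_j^2$ changes the first integral there by an element of $S^1$.
\end{proof}

\subsection{Computing the logarithmic correction}
\begin{prop}\label{first}
For $\zeta_j=c_j\ln s$ and $A=\az$, we have $\cN\in S^{2,2}$ and $\Pi_j^K\in S^3$.
\end{prop}
\begin{proof}
We begin with $\zeta=0$. Away from the sets $\{\chi_j=1\}$, $\cN$ decays rapidly, because $\sum f^k$ is coclosed. On $\{\chi_j=1\}$,
\[
\cN=\cN[\eta,\bar A^{M_j(s)}]+P[\bar A](\theta\beta\n)+S^{3,\infty}.
\]
The $0$-component of the first term is $\dot M_j\bar D_n\pa_M\bar A^M_n\in S^{2,\infty}$. Its $m$-component is $\pa_s^2\bar A_m^{M_j(s)}=\theta\,\cM(M_jdx^4)_m\n+S^{3,\infty}$. Since $\cM(M_jdx^4+\beta)=0$, formula \eqref{K} shows that $\cN\in S^{2,\infty}$ and $\cN_m=(\mathcal K\beta)_m+S^{3,\infty}$.

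Let $\mathsf e=f^{ex}(s,0)$ and $B_i=\frac12\epsilon_{ill'}\mathsf e_{ll'}$. Modulo $S^{3,\infty}$, we may treat $s$ as a parameter in $\mathcal K\beta$, and replace $\beta$ by its linear part
\[
\beta'_i=\tfrac12\xi^l\mathsf e_{li},\qquad \beta'_4=\xi^l\mathsf e_{l4}.
\]
The component $\beta_0$ does not enter the $m$-components of the static operator. For fixed $\mathsf e$ we have $\cM\beta'=0$, so $\mathcal K\beta'=P[\bar A](\theta\beta'\n)$. This operator is symmetric and annihilates $\psi^K$, and $\bar D_m\psi_i^K-\bar D_i\psi^K_m=\bar D_K\bar F_{mi}$. Green's formula gives
\[
\Pi^K_j=\lim_{r\to\infty}\int_{|\xi|=r}\omega_i\big(f^j_{Km}\mathsf e_{mi}-\beta'_m\pa_Kf^j_{mi}\big)+S^3 .
\]
For $K=4$ the integrand vanishes. Let $K\le3$. From $\omega_i\pa_Kf^j_{4i}=2\omega_Kr^{-3}$, the two terms with $m=4$ give $-\frac{4\pi}3\mathsf e_{K4}$ and $-\frac{8\pi}3\mathsf e_{K4}$. From $\omega_i\pa_Kf^j_{li}=r^{-1}f^j_{Kl}$, those with $m\le3$ give $-\frac{8\pi}3\sigma_jB_K$ and $-\frac{4\pi}3\sigma_jB_K$. Therefore
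\begin{equation}\label{force}
\Pi_j^i=-4\pi\big(\pa_i\varphi^{ex}(s,0)+\sigma_jB_i\big)+S^3,\qquad \Pi_j^4\in S^3 .
\end{equation}

Modulo $S^3$ we may evaluate this with all $b_k=0$. Write $u_k=\cosh d\,u_j+\sinh d\,\nu$, with $\nu\in u_j^\perp$ a unit vector and $\cosh d=\gamma_{jk}$. At the point $su_j$ we have $r_k=s\sinh d$ and $\nabla_\xi r_k=-\cosh d\,\nu$. The magnetic field of the $k$-th charge there is parallel to the relative velocity, so it is unchanged by the boost between the two frames. Thus this charge contributes
\[
-\frac{\cosh d}{s^2\sinh^2d}\,\nu\quad\text{to }\nabla\varphi^{ex},\qquad \frac{\sigma_k}{s^2\sinh^2d}\,\nu\quad\text{to }B.
\]
By \eqref{cj} and \eqref{force}, $\Pi_j^i=-4\pi c_j^is^{-2}+S^3$. Now apply Lemma \ref{vary}(b) with $p=2$ and $\mathsf a=c_j\ln s$. It adds $4\pi c_j^is^{-2}+S^3$, which cancels the leading term.
\end{proof}

\subsection{Higher order corrections}
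\begin{prop}\label{step}
Let $p\ge2$, and let $(\zeta,A)$ be admissible with $\cN\in S^{p,2}$ and $\Pi^K_j\in S^{p+1}$. By adding elements of $S^{p-1}$ to $\zeta$ and of $S^{p,0}$ to $A$, we can achieve $\cN\in S^{p+1,2}$ and $\Pi_j^K\in S^{p+2}$.
\end{prop}
\begin{proof}
\emph{Step 1: at the monopoles.} On $\cC_j$ let $G=-\chi_j\cN+\sum_K\Pi_j^K\phi^K$. Lemma \ref{inner} gives $a\in S^{p,0}$ with $La=G$. By \eqref{cons}, \eqref{comp} and $g-\eta\in S^{2,-1}$, we have $\bar D_m\cN_m\in S^{p+1,2}$, and hence $\bar D_mG_m\in S^{p+1,2}$. By \eqref{divL}, the field $\lambda=\bar D_ma_m\in\cH$ solves
\[
-\bar D_n\bar D_n\lambda=\bar D_mG_m .
\]
This is the $0$-component of the equation in Lemma \ref{inner}, for which the orthogonality conditions are empty. So $\lambda\in S^{p+1,0}$, and
\[
P[\bar A]a=La+\pa_s^2a+\bar D(\lambda-\pa_sa_0)=G+S^{p+1,1}.
\]
We add $\chi_ja$ to $A$ for each $j$. Away from the sets $\{\chi_j=1\}$ we have $S^{p,2}=S^{p+1,1}$. So by Lemma \ref{vary}(a) the new error satisfies $\cN\in S^{p+1,1}$.

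\emph{Step 2: the abelian field.} Let $G_I=\theta\n\cdot\cN_I\in S^{p+1,1}$, so that $\cN=\theta G\n+S^{p+1,\infty}$. By \eqref{cons}, the $g$-divergence of $G$ is $D^I(\theta\n)\cdot\cN_I\in S^{p+1,\infty}$. Passing from $g$ to $\eta$ costs $S^{p+3,1}$, so $\pa^\mu G_\mu\in S^{p+1,3}$. Let $w=\Box^{-1}G$. Lemma \ref{outer}, applied to $G\in S^{p,2}$, to $\pa G\in S^{p+1,2}$ and to $\pa^\mu G_\mu$, gives
\begin{equation}\label{w}
w\in S^{p,0},\qquad \pa w\in S^{p+1,0},\qquad \cM w=-G+d(\pa^\mu w_\mu)=-G+S^{p+1,2}.
\end{equation}
We subtract from $w$ the differential of
\[
\sum_j\chi_j\Big(\xi^iw_i(s,0)-\int_s^\infty w_0(s',0)ds'\Big).
\]
This preserves $\cM w$ and the first two bounds in \eqref{w}, and it makes $w_\mu(s,0)=0$ in every rest frame. Thus on $\cC_j$
\[
w=\mathsf m_j(s)dx^4+w',\qquad \mathsf m_j=w_4(s,0)\in S^p,\qquad w'\in S^{p+1,-1}.
\]
The term $\mathsf m_j$ is absorbed by a change of scale. The field $Z=\pa_M\bar A^M|_{M=1}$ satisfies $P[\bar A]Z=0$ and $Z-\theta\n\,dx^4\in S^{0,\infty}$. Define
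\[
a=\theta w\n+\sum_j\chi_j\mathsf m_j(Z-\theta\n\,dx^4)\in S^{p,0}.
\]
On $\{\chi_j=1\}$ we have $a=\mathsf m_jZ+\theta w'\n$. The components of $P[\bar A](\mathsf m_jZ)$ are $\dot{\mathsf m}_j\bar D_nZ_n$ and $\ddot{\mathsf m}_jZ_m$. So this term equals $\theta\cM(\mathsf m_jdx^4)\n$ modulo $S^{p+1,\infty}$. Using \eqref{K} for $w'$, we obtain
\[
P[\az]a=\theta(\cM w)\n+S^{p+1,\infty}.
\]
This also holds away from the sets $\{\chi_j=1\}$, where the difference decays rapidly. We add $a$ to $A$. By \eqref{w} and Lemma \ref{vary}(a), the new error satisfies $\cN\in S^{p+1,2}$.

\emph{Step 3: the obstructions.} Now $\Pi_j^K\in S^{p+1}$ with $p+1\ge3$. For each $j$ apply Lemma \ref{vary}(b), with $p+1$ in place of $p$ and with
\[
\mathsf a^K(s)=\frac1{4\pi}\int_s^\infty(s'-s)\Pi_j^K(s')ds'\in S^{p-1}.
\]
This keeps $\cN\in S^{p+1,2}$ and gives $\Pi_j^K\in S^{p+2}$.
\end{proof}

\begin{prop}\label{formal}
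There is an admissible pair with $\zeta_j-c_j\ln s\in S^1$ such that $\cN$ and all its covariant derivatives are $O(R^{-p})$ for every $p$.
\end{prop}
\begin{proof}
Start from Proposition \ref{first} and apply Proposition \ref{step} for $p=2,3,\dots$. We sum the increments by Borel's method. That is, we multiply the $p$-th increments of $\zeta$ and $A$ by $1-\chi(s/T_p)$ and $1-\chi(|z|/T_p)$ respectively, with $T_p\to\infty$ fast enough. For every $p$, the sum differs from the $p$-th pair by elements of $S^{p-1}$ and $S^{p,0}$. By Lemma \ref{vary}, its error lies in $S^{p,2}$.
\end{proof}

\section{Scattering from infinity}
From now on $g,A,F,D,\cL$ refer to the pair of Proposition \ref{formal}, and we increase $T$ when necessary.

\subsection{The energy}
Let $X$ be the future unit normal of $\Sigma_\tau$ for $g$. It differs by $S^{2,-1}$ from the normal for $\eta$, which is homogeneous of degree zero and equals $u_j$ on $\cC_j$. With \eqref{comp}, this gives
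\begin{equation}\label{X}
|\nabla X|\lesssim\tau^{-1},\qquad F(X,\cdot)\in S^{2,0},\qquad D_XF\in S^{2,0}.
\end{equation}
We measure tensors with the Riemannian metric $g+2X\otimes X$, and write $\langle\cdot,\cdot\rangle$ for the pointwise inner product. We put $\|\cdot\|=\|\cdot\|_{L^2(\Sigma_\tau)}$ and $\|a\|_h=\sum_{h'\le h}\|D^{h'}a\|$, where $D$ includes all five directions. The symbol $\top$ denotes the part orthogonal to $X$.

Let $|a|_*=|[\theta\n,a]|+\rho^{-1}|a|$. We have $|[\theta\n,a]|\lesssim|D_4a|+\rho^{-1}|a|$. The inequalities of Kato and Hardy, applied to the components of $a$ in a parallel frame, then give
\begin{equation}\label{hardy}
\big\||a|_*\big\|\lesssim\|D^\top a\| .
\end{equation}
Splitting each factor into its parts along and orthogonal to $\n$, we find for $G\in S^{2,0}$ that
\begin{equation}\label{br}
|[G,a]|\lesssim\tau^{-1}|a|_*,\qquad |[G,a]\cdot a'|\lesssim\tau^{-1}|a|_*|a'|_*,\qquad |[F,a]\cdot a'|\lesssim\rho^{-1}|a|_*|a'|_* .
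\end{equation}
The operator $(Wa)_I=-2[F^\top_{IJ},a^J]$ is symmetric. Define
\[
\cE[a,a'](\tau)=\frac12\int_{\Sigma_\tau}\langle Da,Da'\rangle+\langle Wa,a'\rangle,\qquad \cE[a]=\cE[a,a].
\]
By \eqref{hardy} and \eqref{br}, $|\cE[a,a']|\lesssim\|Da\|\|Da'\|$.

Let $e_K$ be the pullback by $\Psi$ of the $K$-th coordinate vector field of the $j$-th rest frame. It is parallel for $g$. Our approximate zero modes are
\[
Y_j^K=\chi_jF(e_K,\cdot).
\]
On $\cC_j$ we have $e_i=\pa_i-\dot\zeta^i\pa_s+S^{2,-1}$ and $e_4=\pa_4$. So by \eqref{comp}, $Y_j^K=\chi_j\bar F^{M_j(s)}(\pa_K,\cdot)+S^{2,0}$. By \eqref{curv}, $\cL Y_j^K$ consists of rapidly decaying terms and of terms containing derivatives of $\chi_j$, which are $O(R^{-4+\ve})$. Integrating over $r\lesssim\tau$, we get
\begin{equation}\label{Y}
\|D(Y_j^K-\chi_j\psi^K)\|\lesssim\tau^{-1},\qquad \|DY_j^K\|\lesssim1,\qquad \|\cL Y_j^K\|\lesssim\tau^{-2}.
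\end{equation}

\begin{lem}\label{energy}
Let $a$ be smooth, with compact support in every bounded range of $\tau$. For large $\tau$,
\begin{gather}
\Big|\frac d{d\tau}\cE[a]\Big|\lesssim\tau^{-1}\|Da\|^2+\|\cL a\|\|Da\|,\label{E1}\\
|\cE[a,Y_j^K]|\lesssim\tau^{-1}\|Da\|.\label{E2}
\end{gather}
If moreover $\int_{\Sigma_\tau\cap\cC_j}a\cdot\phi^Kd\xi=0$ for all $j$ and $K$, then
\begin{equation}\label{E3}
\cE[a]\gtrsim\|Da\|^2 .
\end{equation}
\end{lem}
\begin{proof}
The energy is the flux of the current
\[
\mathcal J_I=\langle D_Ia,D_Xa\rangle-\tfrac12X_I\big(g^{JJ'}\langle D_Ja,D_{J'}a\rangle+\langle Wa,a\rangle\big).
\]
Since $g$ is flat, its divergence is
\[
\langle D^ID_Ia-Wa,D_Xa\rangle+\langle D^Ia,[F(\pa_I,X),a]\rangle-\tfrac12\langle(D_XW)a,a\rangle+O\big(|\nabla X|(|Da|^2+|a|_*^2)\big).
\]
By \eqref{X} and \eqref{br}, this equals $-\langle\cL a,D_Xa\rangle+O(\tau^{-1}(|Da|^2+|a|_*^2))$. With \eqref{hardy}, we obtain \eqref{E1}.

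On $\cC_j$ we have
\begin{equation}\label{crude}
|A-\bar A|\lesssim\tau^{-1},\qquad |g-\eta|+|X-\pa_s|\lesssim\tau^{-\frac32}\rho,\qquad |\pa g|\lesssim\tau^{-\frac32}.
\end{equation}
By \eqref{Y}, it suffices to prove \eqref{E2} with $\chi_j\psi^K$ in place of $Y_j^K$. This field is $O(\rho^{-2})$, its derivatives are $O(\rho^{-3})$, and its $s$-derivative is $O(\tau^{-1}\rho^{-2})$. Since $\rho^{-2}\in L^2$, \eqref{hardy} and \eqref{crude} give
\[
2\cE[a,\chi_j\psi^K]=\int a\cdot L(\chi_j\psi^K)d\xi+O(\tau^{-1}\|Da\|).
\]
As $L\psi^K=0$, we have $\|\rho L(\chi_j\psi^K)\|\lesssim\tau^{-3/2}$. This proves \eqref{E2}.

For \eqref{E3}, choose functions $\vartheta_0,\dots,\vartheta_N$ on $\Sigma_\tau$ with $\sum\vartheta_j^2=1$ and $|\nabla\vartheta_j|\lesssim(\rho\ln\tau)^{-1}$. For $j\geq1$ we take $\vartheta_j=1$ on $\{r_j\le\tau^{1/4}\}$, with support in $\{r_j\le\tau^{1/2}\}$. By \eqref{hardy},
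\[
\sum_{j=0}^N\|D^\top(\vartheta_ja)\|^2=(1+o(1))\|D^\top a\|^2\qquad\text{as }\tau\to\infty.
\]
So it suffices to show that $\|D^\top a'\|^2+\int\langle Wa',a'\rangle\gtrsim\|D^\top a'\|^2$ for each $a'=\vartheta_ja$. For $j=0$, the potential term is $O(\tau^{-1/4})\|D^\top a'\|^2$ by \eqref{br}. For $j\ge1$, \eqref{crude} shows that the two sides are $\cB(a',a')$ and $\|a'\|_\cH^2$, up to $O(\tau^{-1/2})\|a'\|^2_\cH$. Since $\vartheta_j\phi^K=\phi^K$, we can apply \eqref{coer}.
\end{proof}

\subsection{Backward energy estimate}
\begin{prop}\label{back}
Let $h\ge1$, and let $p$ be large in terms of $h$. Let $a$ be as in Lemma \ref{energy} on $\{\tau\geq\tau_0\}$, with $\tau_0\geq T$. Suppose that $a$ vanishes for large $\tau$ and that $\|\cL a\|_{h-1}\le\tau^{-p}$ for $\tau\ge\tau_0$. Then
\[
\|a\|_h\le C_{h,p}\,\tau^{3h-p}\qquad\text{for }\tau\ge\tau_0,
\]
with $C_{h,p}$ independent of $a$ and $\tau_0$.
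\end{prop}
\begin{proof}
Let $h=1$. We have $\int Y_j^K\cdot\phi^{K'}d\xi=\delta^{KK'}+O(\tau^{-1})$. So for each $\tau$ there are unique numbers $\mathsf a_j^K(\tau)$ such that the spacetime field
\[
a^\tau=a-\sum_{j,K}\mathsf a_j^K(\tau)Y_j^K
\]
satisfies the orthogonality conditions of Lemma \ref{energy} on $\Sigma_\tau$. In $a^\tau$ the coefficients are constants, and $D$ does not act on them. Differentiating the orthogonality conditions in $\tau$ and using \eqref{hardy}, we get $|\dot{\mathsf a}|\lesssim\|Da^\tau\|$. Define
\[
\Theta(\tau)^2=\cE[a^\tau](\tau)+\tau^{-2}|\mathsf a(\tau)|^2 .
\]
By \eqref{E3}, $\Theta\approx\|Da^\tau\|+\tau^{-1}|\mathsf a|$.

The derivative of $\cE[a^\tau](\tau)$ has two parts. The first is the derivative with frozen coefficients. It is bounded by \eqref{E1}, where $\|\cL a^\tau\|\lesssim\|\cL a\|+\tau^{-2}|\mathsf a|$ by \eqref{Y}. The second is $-2\sum\dot{\mathsf a}_j^K\cE[a^\tau,Y_j^K]$, which is $O(\tau^{-1}\Theta^2)$ by \eqref{E2}. The derivative of $\tau^{-2}|\mathsf a|^2$ is also $O(\tau^{-1}\Theta^2)$. Hence
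\[
\Big|\frac d{d\tau}\Theta^2\Big|\lesssim\tau^{-1}\Theta^2+\|\cL a\|\Theta .
\]
Gr\"onwall's inequality gives, for a fixed $C_0$ and $p>C_0+1$,
\[
\Theta(\tau)\lesssim\int_\tau^\infty(\tau'/\tau)^{C_0}\|\cL a\|(\tau')d\tau'\lesssim\tau^{1-p}.
\]
Thus $\|Da\|\lesssim\tau\Theta\lesssim\tau^{2-p}$. Since $|\frac d{d\tau}\|a\|^2|\lesssim\tau^{-1}\|a\|^2+\|a\|\|Da\|$, we get $\|a\|\lesssim\tau^{3-p}$ in the same way.

For $h>1$, let $D_e^{h-1}$ be a product of $h-1$ derivatives along the vectors of a parallel frame. All covariant derivatives of $F$ are bounded, so
\[
\|\cL D_e^{h-1}a\|\lesssim\|\cL a\|_{h-1}+\|a\|_{h-1}.
\]
The result follows by induction, applying the case $h=1$ to $D_e^{h-1}a$.
\end{proof}

\subsection{Taking the limit}
We look for a solution $A+a$ in the background Lorenz gauge $\lambda:=D^Ia_I=0$. We first solve the reduced system
\begin{equation}\label{red}
\cN_I[g,A+a]=D_I\lambda+[a_I,\lambda].
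\end{equation}
By \eqref{P}, this is the semilinear wave system $\cL a=-\cN+Q(a)$, where $Q$ is a sum of terms $[a,Da]$ and $[a,[a,a]]$. For $h\ge3$, the Kato and Sobolev inequalities give $\|Q(a)\|_{h-1}\lesssim\|a\|_h^2+\|a\|_h^3$.

For large $\Lambda$, let $a_\Lambda$ be the solution of
\[
\cL a_\Lambda=-\chi(|z|/\Lambda)\cN+Q(a_\Lambda)
\]
which vanishes for large $\tau$. By finite speed of propagation it has compact spatial support. It extends smoothly backward as long as $\|a_\Lambda\|_3$ stays bounded.

Fix $h\ge3$ and a large $p>3h$. Suppose that $\|a_\Lambda\|_h\le\tau^{-p}$ for $\tau\ge\tau_0$. By Proposition \ref{formal}, $\|\cL a_\Lambda\|_{h-1}\lesssim\tau^{-2p}$ there, uniformly in $\Lambda$. Proposition \ref{back} then gives
\[
\|a_\Lambda\|_h\le C\tau^{3h-2p}\le\tfrac12\tau^{-p},
\]
provided $\tau_0\ge T_{h,p}$, where $T_{h,p}$ does not depend on $\Lambda$. By continuity, $a_\Lambda$ exists and satisfies $\|a_\Lambda\|_h\le\tau^{-p}$ for all $\tau\geq T_{h,p}$.

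Fix one such $p_0$ for $h=3$, and take $T=T_{3,p_0}$. On each bounded interval $[T,T_{h,p}]$, persistence of regularity bounds $\|a_\Lambda\|_h$ uniformly in $\Lambda$. A subsequence therefore converges in $C^\infty_{loc}(\Omega_T)$ to a solution $a$ of \eqref{red} with
\begin{equation}\label{rapid}
\|a\|_h\lesssim\tau^{-p}\qquad\text{for all $h$ and $p$.}
\end{equation}

\subsection{The original system}
We apply \eqref{cons}, for the connection $A+a$, to \eqref{red}. This gives
\[
(D^I+[a^I,\cdot])(D_I+[a_I,\cdot])\lambda=0 .
\]
Using $\|\lambda\|_{L^6}\lesssim\|D\lambda\|$, we obtain $\|D^ID_I\lambda\|\lesssim\|a\|_3\|D\lambda\|\lesssim\tau^{-1}\|D\lambda\|$. The proof of \eqref{E1} applies to $\lambda$, with $W=0$; the integration by parts is justified by \eqref{rapid}. It shows that $|\frac d{d\tau}\|D\lambda\|^2|\lesssim\tau^{-1}\|D\lambda\|^2$. Hence for some $C$,
\[
\|D\lambda\|(\tau)\le(\tau'/\tau)^C\|D\lambda\|(\tau')\qquad\text{for }\tau'\ge\tau .
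\]
By \eqref{rapid}, the right side tends to zero as $\tau'\to\infty$. So $\lambda=0$ by \eqref{hardy}, and $\cN[g,A+a]=0$.

For large $T$, the map $\Psi$ is a diffeomorphism of $\Omega_T$ onto a set containing a half-space $\{t\ge T_0\}$, and it is an isometry from $g$ to $\eta$. The pushforward of $A+a$, written in a global trivialization, is a smooth solution of \eqref{YMH}.

\subsection{Asymptotics}
It remains to verify (1)--(3) in Theorem \ref{main}. By \eqref{rapid}, $a$ and its derivatives decay pointwise faster than any power of $t$. The same holds in $L^2$ on time slices, because for $|x|\gg t$ the leaves $\Sigma_\tau$ are time slices and $\Psi$ is the identity. So $a$ may be ignored.

Let $(t,x)=\Psi(b_j+su_j+\xi)$ with $\chi_j=1$. This covers $\{|x-x_j(t)|\le\kappa_0t\}$ if $\kappa_0$ is small. We have $t=\gamma_js+O(\rho+\ln s)$ and $\pi_j(t,x)=b_j+\xi+\zeta_j(s)$. The profile $A^{\sigma_j,v_j}(x-x_j(t))$ is $\bar A$ evaluated at $\xi^*=\pi_j(0,x-x_j(t))$. By \eqref{cj},
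\[
\xi^*-\xi=c_j\ln(\gamma_js/t)+(\zeta_j-c_j\ln s)=O(t^{-1+\ve}\rho).
\]
The first derivatives of this difference, and $\pa\Psi-\mathrm{Id}$, are $O(t^{-1+\ve})$. Also $|\pa\bar A|+|\pa^2\bar A|\lesssim\rho^{-1}$ and $|\pa\bar F|\lesssim\rho^{-3}$. Together with \eqref{comp}, this proves (1).

Outside these regions $\rho\approx R$. There $F=O(R^{-2+\ve})$ and $|\Phi|=1-\sum_kr_k^{-1}+O(R^{-2+\ve})$. At the image point $z$ we have $r_k=|\pi_kz|+O(R^\ve)$, and $|\pi_kz|^2=\eta(z,u_k)^2+\eta(z,z)$. This proves (2).

A monopole with velocity $v_j$ has energy $4\pi\gamma_j$. By (1) and (2), the conserved energy tends to $4\pi\sum\gamma_j$, so it equals this number. Finally, $\bar A_4$ has a single zero, which is nondegenerate, and $|\bar A_4|\to1$ at infinity. After increasing $T_0$, the statement about the zeros of $\Phi$ follows from the $C^1$ bound in (1) and from (2). This completes the proof of Theorem \ref{main}.\qed

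\begin{thebibliography}{99}
\bibitem{AH} M. Atiyah and N. Hitchin. \emph{The geometry and dynamics of magnetic monopoles}. Princeton University Press, 1988.
\bibitem{BLL} D. Bak, C. Lee and K. Lee. Dynamics of BPS dyons: effective field theory approach. \emph{Phys. Rev. D} 57, 1998.
\bibitem{Bo} V. Borges. Modified scattering and asymptotic completeness for a massive Dirac-wave system in dimension three. arXiv:2611.18854.
\bibitem{C} X. Chen. Asymptotics and scattering for massive Maxwell-Klein-Gordon equations. arXiv:2309.15834.
\bibitem{CL} X. Chen and H. Lindblad. Asymptotics and scattering for wave-Klein-Gordon systems. arXiv:2301.07083.
\bibitem{CM} R. C\^ote and C. Mu\~noz. Multi-solitons for nonlinear Klein-Gordon equations. \emph{Forum Math. Sigma} 2, 2014.
\bibitem{DMWY} W. Dai, H. Mei, D. Wei and S. Yang. The Maxwell-Klein-Gordon equation with scattering data. arXiv:2302.08732.
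\bibitem{EM} D. Eardley and V. Moncrief. The global existence of Yang-Mills-Higgs fields in 4-dimensional Minkowski space, I and II. \emph{Comm. Math. Phys.} 83, 1982.
\bibitem{GM} G. Gibbons and N. Manton. The moduli space metric for well-separated BPS monopoles. \emph{Phys. Lett. B} 356, 1995.
\bibitem{He} L. He. Scattering from infinity of the Maxwell Klein Gordon equations in Lorenz gauge. arXiv:2012.10543.
\bibitem{Hi} P. Hintz. Gluing small black holes along timelike geodesics I: formal solution. Preprint, 2023.
\bibitem{JT} A. Jaffe and C. Taubes. \emph{Vortices and monopoles}. Birkh\"auser, 1980.
\bibitem{K} I. Kadar. Construction of multi-soliton solutions for the energy critical wave equation in dimension 3. Preprint, 2024.
\bibitem{KMR} J. Krieger, Y. Martel and P. Rapha\"el. Two-soliton solutions to the three-dimensional gravitational Hartree equation. \emph{Comm. Pure Appl. Math.} 62, 2009.
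\bibitem{LS} H. Lindblad and V. Schlue. Scattering from infinity for semilinear wave equations satisfying the null condition or the weak null condition. arXiv:1711.00822.
\bibitem{M77} N. Manton. The force between 't Hooft-Polyakov monopoles. \emph{Nucl. Phys. B} 126, 1977.
\bibitem{M82} N. Manton. A remark on the scattering of BPS monopoles. \emph{Phys. Lett. B} 110, 1982.
\bibitem{M85} N. Manton. Monopole interactions at long range. \emph{Phys. Lett. B} 154, 1985.
\bibitem{Ma} Y. Martel. Asymptotic $N$-soliton-like solutions of the subcritical and critical generalized Korteweg-de Vries equations. \emph{Amer. J. Math.} 127, 2005.
\bibitem{MM} Y. Martel and F. Merle. Construction of multi-solitons for the energy-critical wave equation in dimension 5. \emph{Arch. Ration. Mech. Anal.} 222, 2016.
\bibitem{Me} F. Merle. Construction of solutions with exactly $k$ blow-up points for the Schr\"odinger equation with critical nonlinearity. \emph{Comm. Math. Phys.} 129, 1990.
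\bibitem{PS} M. Prasad and C. Sommerfield. Exact classical solution for the 't Hooft monopole and the Julia-Zee dyon. \emph{Phys. Rev. Lett.} 35, 1975.
\bibitem{St} D. Stuart. The geodesic approximation for the Yang-Mills-Higgs equations. \emph{Comm. Math. Phys.} 166, 1994.
\bibitem{T} C. Taubes. Stability in Yang-Mills theories. \emph{Comm. Math. Phys.} 91, 1983.
\end{thebibliography}

\end{document}
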